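\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Dfn}{Definition}[section]
\newtheorem{Exmp}{Example}[section]
\newtheorem{Rmk}{Remark}[section]

\def\bC{{\mathbf C}}
\def\bP{{\mathbf P}}
\def\bQ{{\mathbf Q}}
\def\bZ{{\mathbf Z}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cW{{\mathcal W}}
\def\Mst{\overline{\mathcal M}}
\def\Mbar{\overline{M}}
\def\ord{\mathop{\rm ord}\nolimits}
\def\age{\mathop{\rm age}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Rea{\mathop{\rm Re}\nolimits}
\def\Pic{\mathop{\rm Pic}\nolimits}
\def\KS{\mathop{\rm KS}\nolimits}
\def\QED{{{} \hfill QED }\par \medskip}

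\begin{document}
\title{Determinant Bundles and Subvarieties of General Type\\
in the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for $g\ge 24$, every irreducible subvariety of the moduli space $M_g$ of
codimension less than $g/400$ is of general type. The linear order is optimal, since the
hyperelliptic locus has codimension $g-2$. The proof uses two constructions which also appear in the theory of
ghost systems in \cite{AU}: the comparison of determinant bundles on a nodal curve and on its
normalization, and the wedge product of a frame of differentials. We also obtain a slope
inequality for families of stable curves which holds outside a locus of prescribed codimension.
As an application we show that $M_g$ has no non-trivial birational automorphism when $g$ is large.
\end{abstract}

\tableofcontents

\section*{Introduction}

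The moduli space $M_g$ of complex curves of genus $g$ is of general type for $g\ge 24$
(\cite{HM}, \cite{EH}) and for $g=22,23$ (\cite{FJP}). It nevertheless contains large unirational
subvarieties, such as the hyperelliptic locus, whose codimension is $g-2$. One is led to ask how
large a subvariety of $M_g$ can be without being of general type. For the moduli space of
principally polarized abelian varieties this question goes back to Freitag \cite{Fr}, and it was
answered for divisors by Tsuyumine \cite{Ts} and in codimension growing linearly with $g$ by
Weissauer \cite{We}. For $M_g$ we know of no earlier result covering all subvarieties of a given
positive codimension, not even all divisors.

We shall settle the order of magnitude. {\em For $g\ge 24$, every irreducible subvariety of $M_g$
of codimension less than $g/400$ is of general type.} No assumption is made on the singularities
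of the subvariety or on its position with respect to the boundary. We deduce that {\em for large
$g$ the function field of $M_g$ has no automorphism over $\bC$ other than the identity.} The
constant $1/400$ is not claimed to be sharp.

Our proof has parallels in the treatment of determinant bundles by Andersen and Ueno \cite{AU}. There
the determinant line of a curve is a line of ghost vacua. It is spanned by the wedge product of a
frame of differentials, it does not change when a node is normalized, and a fractional power of it
is used to cancel the curvature of another bundle. Our argument is algebro-geometric
and runs as follows.

Let $Z\subset M_g$ have codimension $k$. Away from the boundary, its canonical class is the
determinant $\lambda_2$ of the quadratic differentials, minus the determinant of the conormal
bundle. We wedge a frame of the conormal bundle and evaluate it at $k$ points of the curve. This
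shows that the conormal determinant is dominated by the fractional multiple $k\kappa/(g-1)$ of the
Mumford class. It remains to pay for the poles along the boundary. Harris and Mumford do this with
the Brill--Noether divisor, but that divisor may contain $Z$. We therefore glue about $k$ pairs of
points on the curve and use the Brill--Noether divisor in the higher genus. We prove that it does
not contain the resulting nodal curves, whatever $Z$ may be, and we carry its equation back to
genus $g$ through the normalization.

Several ingredients have a history. Gluing pairs of points so as to reach maximal gonality is a
device which Aprodu \cite{Ap} used for Green's conjecture, under a hypothesis on the dimensions of
the varieties of pencils. The quadratic differentials with which we bound these dimensions were
introduced by Arbarello and Cornalba \cite{AC1}. Without any gluing our slope inequality is that of
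Harris--Mumford and Konno \cite{Ko}, and moving divisors of slope $6+O(1/g)$ were constructed by
Farkas and by van der Geer and Kouvidakis (see \cite{CFM}). Bounding subsheaves of direct images by
the nefness of the relative canonical class is familiar from \cite{Xi}. Ages of automorphisms are
used as in \cite{HM}; they are also combined with slopes in \cite{CG}, for curves through a general
point of $M_g$. Bakker and Grushevsky \cite{BG} have recently shown that the slope of $\Mbar_g$
tends to zero. We need their theorem only for the statement on birational automorphisms.

The paper is arranged as follows. In section 1 we fix the notation for determinant bundles, recall
the results of Harris and Mumford, and state the main theorem.

In section 2 we bound the dimension of the space of pencils on the general curve of an arbitrary
subvariety. In section 3 we apply this bound to nodal curves and derive the slope inequality.

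In section 4 we estimate the conormal determinant. This gives a lower bound for the canonical class
of a smooth model of $Z$, with one error term for each divisor along which the curve degenerates.
In section 5 these error terms are controlled by a trace formula.

In section 6 we prove the main theorem and determine the birational automorphisms of $M_g$.

\section{Determinant Bundles}

We work over $\bC$ and assume $g\ge 4$. Let $\Mst_{g,n}$ be the stack of stable $n$-pointed curves
of genus $g$ and let $\Mbar_g$ be the coarse space of $\Mst_g$. The smooth curves without
non-trivial automorphisms form a fine moduli space $M_g^0$, whose complement in $M_g$ has
codimension $g-2$. A variety is said to be of general type if a smooth projective model of it is.
Divisor classes have rational coefficients, and classes on $\Mst_g$ are regarded as $\bQ$-Cartier
classes on $\Mbar_g$. We keep the same letter for a class and its pull-backs.

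A numerical class of cycles on a projective variety is {\it pseudo-effective} if it is a limit of
effective classes. We write $D\succeq D'$ if $D-D'$ is pseudo-effective. This property is preserved
by push-forward and by intersection with a nef divisor.

For the universal curve $\pi$, with relative dualizing sheaf $\omega$, put
$$
\lambda=\det\pi_*\omega,\qquad \lambda_2=\det\pi_*\omega^2 .
$$
The first of these is the line of ghost vacua of \cite[Theorem 3.3]{AU}. Let $\psi_a$ be the
cotangent class at the $a$-th point and let $\kappa$ on $\Mst_{g,n}$ be the push-forward of
$\psi_{n+1}^2$. Let $\delta=\sum_{i\ge0}\delta_i$ be the boundary class of $\Mst_g$. Finally, let
$\delta_{1,\emptyset}$ be the divisor in $\Mst_{g,n}$ of curves with an elliptic tail carrying no
marked point. By an elliptic tail we mean an irreducible component of arithmetic genus one which
meets the rest of the curve in one point.

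We shall use the following standard facts (see \cite{ACG}). The classes $\psi_a$ are nef. The class
$\lambda$ is nef, and it is big on the closure of every subvariety of $M_g$, by the Torelli
theorem. On $\Mst_g$ we have
\begin{equation}
\label{mumford}
\pi_*\omega^2=\Omega^1_{\Mst_g}(\log\delta),\qquad
\lambda_2=13\lambda-\delta,\qquad \kappa=12\lambda-\delta .
\end{equation}
Let
$$
\xi:\Mst_{g,2j}\longrightarrow\Mst_{g+j}
$$
be the map which glues the marked points in pairs. Then
\begin{equation}
\label{glue}
\xi^*\lambda=\lambda,\qquad \xi^*\kappa=\kappa .
\end{equation}
On fibres, the first equality is the isomorphism of \cite[Theorems 3.4 and 3.5]{AU}.

\begin{Lem}
\label{lempush}
Let $\pi:\Mst_{g,a+1}\to\Mst_{g,a}$ forget the last point and put $e=2g-2+a$. Then
$$
\pi_*(\psi_{a+1}\lambda)=e\lambda,\qquad
\pi_*(\psi_{a+1}\kappa)=(e+1)\kappa,\qquad
\pi_*(\psi_{a+1}\delta_{1,\emptyset})=(e-1)\delta_{1,\emptyset}.
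$$
These equalities remain true after base change.
\end{Lem}

{\it Proof}. \quad The class $\psi_{a+1}$ has degree $e$ on a fibre, and degree $e-1$ on the
complement of an unmarked elliptic tail. Moreover $\lambda=\pi^*\lambda$ and
$\kappa=\pi^*\kappa+\psi_{a+1}$. This gives the three formulas. Each left hand side is a Deligne
pairing of line bundles, so it commutes with base change. \QED

If a linear map $\sigma$ of finite order on a vector space $V$ has eigenvalues
$\exp(2\pi\sqrt{-1}\,\theta_i)$ with $0\le\theta_i<1$, we put $\age(\sigma|V)=\sum\theta_i$.
Automorphisms of curves act on differentials by pull-back. We quote two results of Harris and
Mumford.

\begin{Thm}[\cite{HM}]
\label{thmBN}
Let $G=2d-1\ge5$. The closure in $\Mst_G$ of the locus of smooth curves of gonality at most $d$ is
the support of an effective divisor $B_G$ whose class is a positive multiple of
$$
(G+3)\lambda-\frac{G+1}{6}\,\delta_0-\sum_{i\ge1}i(G-i)\,\delta_i .
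$$
\end{Thm}

\begin{Thm}[{\cite[Theorem 2]{HM}}]
\label{thmage}
Let $\sigma\ne1$ be an automorphism of a stable curve $C$ of genus $g\ge4$. Then
$\age(\sigma|H^0(C,\Omega_C\otimes\omega_C))\ge1$, unless $C$ has an elliptic tail outside which
$\sigma$ is the identity.
\end{Thm}

Our main result is the following theorem.

\begin{Thm}
\label{main}
Let $Z\subset M_g$ be an irreducible subvariety of codimension $k$, where $1\le k<g/400$. Let $X$
be a smooth projective variety with a birational morphism to the closure of $Z$ in $\Mbar_g$. Then
$$
K_X\succeq\tfrac{1}{11}\,\lambda .
$$
In particular $Z$ is of general type.
\end{Thm}

The proof occupies sections 2 to 5 and is completed in section 6.

\section{Pencils on the General Curve of a Subvariety}

For a smooth curve $C$ of genus $g$ let $\cG_e(C)$ be the variety of base point free pencils of
degree $e$. Its points are the maps $\varphi:C\to\bP^1$ of degree $e$, up to automorphisms of
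$\bP^1$. Put
$$
\rho_e=2e-g-2 .
$$

\begin{Prop}
\label{proppencil}
Let $Z\subset M_g$ be an irreducible subvariety of codimension $k$ and fix $e$. If $C$ is a general
point of $Z$, then every irreducible component $W$ of $\cG_e(C)$ satisfies
$$
\dim W\le\max\Bigl(\rho_e,\ \frac{\rho_e+k}{2}\Bigr).
$$
\end{Prop}

{\it Proof}. \quad After adding a level structure and shrinking $Z$, we may assume that $Z$ is a
smooth subvariety of a fine moduli space which is \'etale over $\cM_g$. Its conormal space at $C$
is a subspace
$$
N_C\subset H^0(C,\omega_C^2),\qquad \dim N_C=k .
$$
The varieties $\cG_e(C)$ are the fibres of a scheme of finite type over $Z$. Let $\cW$ be one of
its irreducible components which dominates $Z$, with the reduced structure. By generic smoothness
there is a dense open subset $\cW^0\subset\cW$ which is smooth over $Z$. For general $C$, every
component $W$ of $\cG_e(C)$ meets one of the sets $\cW^0$ in a dense open subset $W^0$. Indeed, the
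general fibre of $\cW$ is equidimensional, and the general fibre of $\cW\setminus\cW^0$ has smaller
dimension.

Let $\varphi\in W^0$. Put $L=\varphi^*\cO(1)$ and let $R_\varphi$ be the ramification divisor. Every
tangent vector to $Z$ at $C$ lifts to a first order deformation of the pair $(C,\varphi)$. It is
therefore killed by
$$
d\varphi:H^1(C,T_C)\longrightarrow H^1(C,\varphi^*T_{\bP^1})=H^1(C,L^2).
$$
By Serre duality this says that
\begin{equation}
\label{conormal}
d\varphi\cdot H^0(C,\omega_C\otimes L^{-2})\subset N_C .
\end{equation}

Shrink $W^0$ so that $x=h^0(\omega_C\otimes L^{-2})$ is constant on it. The tangent space to the
space of maps $C\to\bP^1$ at $\varphi$ is $H^0(C,L^2)$, which has dimension $2e-g+1+x$. Hence
\begin{equation}
\label{tangent}
\dim W\le\rho_e+x .
\end{equation}
If $x=0$ we are done, so assume $x\ge1$. The pairs $(\varphi,D)$ with $\varphi\in W^0$ and
$D\in|\omega_C\otimes L^{-2}|$ form a variety of dimension $\dim W+x-1$. By \eqref{conormal},
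$$
(\varphi,D)\longmapsto R_\varphi+D
$$
maps this variety to the projective space of $N_C$, which has dimension $k-1$.

We claim that this map has finite fibres. An effective divisor has only finitely many effective
subdivisors, so there are finitely many choices of $R_\varphi$ and $D$. Since
$\cO(R_\varphi)=\omega_C\otimes L^2$, there are finitely many choices of $L$. For fixed $L$, the
Wronskian is a linear map $\bigwedge^2H^0(L)\to H^0(\omega_C\otimes L^2)$ which kills no non-zero
decomposable vector. It therefore defines a finite morphism on the Grassmannian of pencils in
$H^0(L)$. This proves the claim.

Consequently $\dim W+x\le k$. Adding \eqref{tangent} gives $2\dim W\le\rho_e+k$. \QED

\begin{Exmp}
On a hyperelliptic curve, the maps of degree $e=2s$ which factor through the double cover form a
family of pencils of dimension $2s-2$. Here $k=g-2$, so $(\rho_e+k)/2=2s-2$. Thus the second bound
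in the proposition is attained.
\end{Exmp}

\section{Nodal Curves and the Slope Inequality}

Let $j\ge0$ be such that $G=g+j$ is odd, and put $d=(G+1)/2$.

\begin{Dfn}
We let $U_j\subset M_g$ be the set of curves $C$ on which there are distinct points
$x_1,y_1,\ldots,x_j,y_j$ such that the curve obtained by gluing each $x_a$ to $y_a$ does not lie in
$B_G$.
\end{Dfn}

The set $U_j$ is open, because $\cM_{g,2j}\to\cM_g$ is an open map.

\begin{Prop}
\label{propU}
Every irreducible subvariety $Z\subset M_g$ of codimension $k\le j$ meets $U_j$.
\end{Prop}

{\it Proof}. \quad Let $C$ be a general point of $Z$. Glue $j$ general pairs of points of $C$, and
suppose that the resulting irreducible nodal curve $C'$ lies in $B_G$. Then $C'$ is a limit of
smooth curves with a line bundle of degree $d$ having two independent sections. The relative
compactified Jacobian of a family of integral curves is proper \cite{AK}. So $C'$ carries a torsion
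free sheaf of rank one and degree $d$ with two independent sections.

Let $\cF$ be the subsheaf which these sections generate. It is the direct image of a line bundle
$L'$ on the partial normalization of $C'$ at some $i$ nodes, and
$$
\deg L'+i=\deg\cF\le d .
$$
The two sections generate $L'$. They define a map $\varphi:C\to\bP^1$ of degree $e\le d-i$, with
$\varphi(x_a)=\varphi(y_a)$ for the $j-i$ remaining pairs.

For a fixed $\varphi$ these equalities define a subset of $C^{2j}$ of codimension $j-i$. There are
finitely many possibilities for $e$ and for the set of $i$ nodes, and the points are general. Hence,
for one of these possibilities, $\cG_e(C)$ has a component $W$ with
$$
\dim W\ge j-i .
$$
On the other hand $\rho_e\le2(d-i)-g-2=j-1-2i$. Since $k\le j$, Proposition \ref{proppencil} gives
$$
\dim W\le\max\bigl(j-1-2i,\ j-i-\tfrac12\bigr)<j-i .
$$
This is a contradiction. \QED

We now carry the equation of $B_G$ back to genus $g$.

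\begin{Thm}
\label{thmslope}
The complement of $U_j$ in $M_g$ has codimension at least $j+1$. Let $Y$ be a smooth projective
variety with a family of stable curves of genus $g$ whose general member lies in $U_j$. Then on $Y$
\begin{equation}
\label{slope}
\kappa\succeq\frac{6(g-1)}{G+1}\,\lambda+
\frac{g-1}{G-1}\cdot\frac{2g-3}{2G-3}\cdot\frac{5G-7}{G+1}\,\delta_1 .
\end{equation}
\end{Thm}

{\it Proof}. \quad The first statement follows from Proposition \ref{propU}. Put
$b_i=6i(G-i)/(G+1)$, so that $b_i\ge1$ for $1\le i\le G/2$. By Theorem \ref{thmBN} and
\eqref{mumford}, the class of $B_G$ is a positive multiple of
$$
\kappa-\frac{6(G-1)}{G+1}\,\lambda-\sum_{i\ge1}(b_i-1)\delta_i .
$$
Put $Y_a=Y\times_{\Mst_g}\Mst_{g,a}$. This is an integral projective variety, since it is flat over
$Y$ with integral generic fibre. By assumption the image of $Y_{2j}$ under $\xi$ is not contained in
$B_G$. Nor is it contained in any $\delta_i$ with $i\ge1$. So all these divisors pull back to
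effective divisors on $Y_{2j}$. Moreover $\xi^*\delta_1-\delta_{1,\emptyset}$ is a sum of boundary
divisors of $\Mst_{g,2j}$, and these are effective on $Y_{2j}$. By \eqref{glue} we obtain
$$
\kappa\succeq\frac{6(G-1)}{G+1}\,\lambda+\frac{5G-7}{G+1}\,\delta_{1,\emptyset}
\qquad\hbox{on }Y_{2j}.
$$

For $a=2j-1,\ldots,0$ in turn, intersect with the nef class $\psi_{a+1}$, push forward to $Y_a$, and
divide by $e=2g-2+a$. By Lemma \ref{lempush} the coefficient of $\lambda$ does not change. The
coefficients of $\kappa$ and $\delta_{1,\emptyset}$ are multiplied altogether by
$$
\prod_{e=2g-2}^{2G-3}\frac{e+1}{e}=\frac{G-1}{g-1}
\qquad\hbox{and}\qquad
\prod_{e=2g-2}^{2G-3}\frac{e-1}{e}=\frac{2g-3}{2G-3}
$$
respectively. On $Y_0=Y$ we have $\delta_{1,\emptyset}=\delta_1$, and \eqref{slope} follows. \QED

\section{The Conormal Determinant}

Let $Z\subset M_g$ be an irreducible subvariety of codimension $k$ with $1\le k<g-2$, and put
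$$
\eta=\frac{k}{g-1},\qquad r=3g-3 .
$$
Let $X$ be a smooth projective variety with a birational morphism to the closure of $Z$, and let
$K$ be its function field. Since $Z$ meets $M_g^0$, there is a universal curve $C_K$ over $K$. Put
$Q=H^0(C_K,\omega^2)$. The dual of the Kodaira--Spencer map is a surjection
$$
\KS:Q\longrightarrow\Omega^1_{K/\bC},
$$
whose kernel has dimension $k$.

The family need not extend over $X$. By \cite{Lo} there is a smooth projective variety, finite and
surjective over $\Mbar_g$, which carries a family of stable curves. Hence we can fix a generically
finite surjective morphism
$$
p:Y\longrightarrow X
$$
from a smooth projective variety, such that $C_K$ extends to a family of stable curves
$\cC\to Y$.

Let $E$ be a prime divisor of $X$, with local ring $\cO_E$, uniformizer $t$ and valuation $v$. We
normalize all extensions of $v$ by $v(t)=1$. Let $F$ be an algebraic closure of $\bC(E)$ and embed
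$\cO_E$ in $F[[t]]$. Let $m$ be the least positive integer such that $C_K$ has a stable model over
$F[[\tau]]$, where $\tau^m=t$. The substitution $\tau\mapsto\exp(2\pi\sqrt{-1}/m)\tau$ lifts to the
stable model. It induces an automorphism $\sigma$ of the closed fibre $C_E$, and $\sigma$ has order
$m$ by the minimality of $m$.

\begin{Dfn}
\label{dfnlocal}
A component of $C_E$ is {\it fixed} if $\sigma$ is the identity on it, and {\it moved} otherwise. We
put
$$
A_E=\age\bigl(\sigma|H^0(C_E,\omega^2)\bigr),\qquad
N_E=\sum_{S\ {\rm moved}}\deg(\omega|_S).
$$
We put $\varepsilon_E=0$ if $m=1$ and $C_E$ is smooth, and $\varepsilon_E=1$ otherwise. If the
stable model has the local equation $zz'=\tau^n$ at a node $x$, we call $w_x=n/m$ the {\it weight}
of $x$. We let $\delta_E$ be the sum of the weights of all nodes, and $\delta_{1,E}$ the sum of the
weights of the nodes which separate off a subcurve of genus one.
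\end{Dfn}

These numbers vanish for all but finitely many $E$, and on $X$ we have
\begin{equation}
\label{deltas}
\delta=\sum_E\delta_E\,E,\qquad \delta_1=\sum_E\delta_{1,E}\,E .
\end{equation}

The sections of $\omega^2$ on the stable model form a lattice $\Lambda$ in $Q\otimes_KF((\tau))$.
For $q\in Q$ let $v(q)\in\frac1m\bZ$ be its order with respect to $\Lambda$. We use the same
notation for elements of $\bigwedge^rQ$. Put
$$
L_E=\{\,q\in Q\mid v(q)>-1\,\}.
$$

\begin{Lem}
\label{lemlattice}
The set $L_E$ is an $\cO_E$-lattice in $Q$ with the following properties.
\begin{enumerate}
\item A generator $s_E$ of $\bigwedge^rL_E$ has $v(s_E)=-A_E$.
\item $\KS$ maps $L_E$ into $\Omega^1_X(\log E)$, and into $\Omega^1_X$ if $\varepsilon_E=0$.
\item As a rational section of $\omega^2$ on the stable model, an element of $L_E$ has order greater
than $-1$ along every moved component, and non-negative order along every fixed component.
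\end{enumerate}
\end{Lem}

{\it Proof}. \quad Choose a basis $e_1,\ldots,e_r$ of $\Lambda$ with
$\sigma^*e_i=\exp(2\pi\sqrt{-1}\,\theta_i)e_i$ and $0\le\theta_i<1$. Then $\sum\theta_i=A_E$. The
vectors $u_i=\tau^{-m\theta_i}e_i$ are invariant, so they form a basis of $Q\otimes_KF((t))$. We have
$$
v\Bigl(\sum c_iu_i\Bigr)=\min_i\,(v(c_i)-\theta_i),
$$
and this exceeds $-1$ exactly when all the $c_i$ lie in $F[[t]]$. The lattice spanned by the $u_i$
is invariant under the Galois group of $F$ over $\bC(E)$, by the uniqueness of the stable model. It
therefore descends to the $\cO_E$-lattice $L_E$. This also proves (1).

Let $E'$ be a prime divisor of $Y$ mapping onto $E$. At its generic point we have
$p^*\Omega^1_X(\log E)=\Omega^1_Y(\log E')$, and by \eqref{mumford} the Kodaira--Spencer map sends
the regular quadratic differentials of $\cC$ into this sheaf. So for $q\in L_E$ the order of $\KS(q)$
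with respect to $\Omega^1_X(\log E)$ is at least $v(q)>-1$. This order is an integer, since $\KS(q)$
is a rational form on $X$. Hence it is non-negative. If $\varepsilon_E=0$, then $C_K$ extends to a
smooth curve over $\cO_E$, and $L_E$ is its module of quadratic differentials. This proves (2).

The order of $q\in L_E$ along any component $S$ is at least $v(q)>-1$. Suppose that $S$ is fixed and
write $q=\tau^aq'$, where $q'$ is regular and non-zero at the generic point of $S$. Since $q$ is
invariant, $\sigma^*q'=\exp(-2\pi\sqrt{-1}\,a/m)q'$. But $\sigma$ acts trivially on $q'|_S$. So the
order $a/m$ is an integer, and (3) follows. \QED

\begin{Prop}
\label{propcanonical}
On $X$ we have
\begin{equation}
\label{canonical}
K_X\succeq\lambda_2-\eta\kappa+\sum_E\Bigl(A_E-\varepsilon_E-\frac{\eta}{2}N_E\Bigr)E .
\end{equation}
\end{Prop}

{\it Proof}. \quad Choose a basis $q_1,\ldots,q_r$ of $Q$ such that $q_1,\ldots,q_k$ is a basis of
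the kernel of $\KS$. Put
$$
s=q_1\wedge\cdots\wedge q_r,\qquad
\Omega=\KS(q_{k+1})\wedge\cdots\wedge\KS(q_r).
$$
Then $\Omega$ is a non-zero rational canonical form on $X$. The element $s$ is a rational section of
$\lambda_2$, so $\sum_Ev_E(s)E$ has class $\lambda_2$, where $v_E$ is the order attached to $E$
above. Let $\nu_E$ be the order of $q_1\wedge\cdots\wedge q_k$ with respect to the lattice
$\bigwedge^k(L_E\cap\ker\KS)$.

By Lemma \ref{lemlattice} (1), the order of $s$ with respect to $\bigwedge^rL_E$ is $v_E(s)+A_E$.
Hence the image of $q_{k+1}\wedge\cdots\wedge q_r$ in the determinant of the free module
$L_E/(L_E\cap\ker\KS)$ has order $v_E(s)+A_E-\nu_E$. By Lemma \ref{lemlattice} (2), a generator of
this determinant is sent to a canonical form with a pole of order at most $\varepsilon_E$. Thus
$\ord_E\Omega\ge v_E(s)+A_E-\nu_E-\varepsilon_E$, and
\begin{equation}
\label{step1}
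K_X\succeq\lambda_2+\sum_E(A_E-\varepsilon_E-\nu_E)E .
\end{equation}

To bound $\sum\nu_EE$ we evaluate the wedge product of the conormal frame at $k$ points. Let
$f:\cC^k\to Y$ be the $k$-fold fibre product of $\cC$, and let $\omega_b$ be the relative dualizing
sheaf of the $b$-th factor. The variety $\cC^k$ is normal, being a local complete intersection which
is regular in codimension one. The classes $\omega_b$ are nef, being pull-backs of $\psi_1$ on
$\Mst_{g,1}$. Put
$$
\Phi(x_1,\ldots,x_k)=\det\bigl(q_a(x_b)\bigr)_{1\le a,b\le k}.
$$
This is a rational section of $\omega_1^2\otimes\cdots\otimes\omega_k^2$. It is regular on the
generic fibre of $f$, and it is non-zero because the $q_a$ are linearly independent. Since $f$ is
flat, its divisor is the sum of an effective horizontal divisor and of components lying over prime
divisors of $Y$.

Let $E'\subset Y$ be a prime divisor mapping onto $E$ with ramification index $e(E')$. The geometric
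fibre of $f$ over the generic point of $E'$ is reduced, and its components are the products
$S_1\times\cdots\times S_k$ of components of $C_E$. Express $q_1,\ldots,q_k$ in a basis of
$L_E\cap\ker\KS$ and expand the determinant. By Lemma \ref{lemlattice} (3), the order of $\Phi$ along
such a component is at least
$$
e(E')\bigl(\nu_E-\#\{\,b\mid S_b\hbox{ is moved}\,\}\bigr).
$$
The degree of $\omega_1\cdots\omega_k$ on this component is $\prod_b\deg(\omega|_{S_b})$. Summing
the products of these two numbers over all components gives
$$
e(E')\bigl((2g-2)^k\nu_E-k(2g-2)^{k-1}N_E\bigr).
$$
On the other hand
$$
f_*\Bigl(\omega_1\cdots\omega_k\cdot\sum_b2\omega_b\Bigr)=2k(2g-2)^{k-1}\kappa .
$$
We now intersect the divisor of $\Phi$ with the nef classes $\omega_1,\ldots,\omega_k$, push forward
to $Y$ and divide by $(2g-2)^k$. We obtain
$$
\eta\kappa\succeq\sum_E\ \sum_{E'\to E}e(E')\Bigl(\nu_E-\frac{\eta}{2}N_E\Bigr)E'+D
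\qquad\hbox{on }Y,
$$
where $D$ is a linear combination of divisors contracted by $p$. Applying $p_*$ and dividing by
$\deg p$ gives
\begin{equation}
\label{step2}
\eta\kappa\succeq\sum_E\Bigl(\nu_E-\frac{\eta}{2}N_E\Bigr)E\qquad\hbox{on }X.
\end{equation}
The proposition is the sum of \eqref{step1} and \eqref{step2}. \QED

\begin{Rmk}
In the language of ghost systems, $\Phi$ is the $k$-point function of the field of spin two in the
state $q_1\wedge\cdots\wedge q_k$. What matters in \eqref{step2} is that the orbifold correction is
$\eta N_E/2$. It is a small multiple of the size of the moved part of $C_E$, even when that part is
much smaller than $k$.
\end{Rmk}

\section{Automorphisms of Degenerate Fibres}

We fix a prime divisor $E$ of $X$ and write $C$, $A$, $N$ for $C_E$, $A_E$, $N_E$. By specializing to
a general point of $E$ we may regard $C$ as a complex curve. For a component $S$ of $C$, let $S^\nu$
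be its normalization and $h$ the genus of $S^\nu$. Let $D_S\subset S^\nu$ be the set of branches of
nodes, and put $n=\#D_S$. Then
$$
N_S=\deg(\omega|_S)=2h-2+n\ge1,
$$
and the space $V_S=H^0(S^\nu,\omega^2_{S^\nu}(D_S))$ has dimension $3h-3+n$. For a node $x$ let
$T_x$ be the tensor product of the cotangent lines of its two branches. There are equivariant exact
sequences
\begin{eqnarray}
\label{seq1}
&&0\to\bigoplus_xT_x\to H^0(C,\Omega_C\otimes\omega_C)\to\bigoplus_SV_S\to0,\\
\label{seq2}
&&0\to\bigoplus_SV_S\to H^0(C,\omega_C^2)\to\bigoplus_x\bC\to0 .
\end{eqnarray}
The last term of \eqref{seq2} is the permutation representation on the nodes. The weights $w_x$ are
positive and constant on orbits of $\sigma$. The local equation $zz'=\tau^{mw_x}$ shows that, if the
orbit of $x$ has length $\ell$,
\begin{equation}
\label{nodeaction}
\sigma^\ell\hbox{ acts on }T_x\hbox{ by }\exp(2\pi\sqrt{-1}\,\ell w_x).
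\end{equation}

\begin{Lem}
\label{lemage}
We have $\age(\sigma|H^0(C,\Omega_C\otimes\omega_C))\le A+\delta_E$.
\end{Lem}

{\it Proof}. \quad Consider an orbit of $\ell$ nodes of weight $w$, and let $\alpha$ be the
fractional part of $\ell w$. By \eqref{nodeaction} this orbit contributes $\alpha+(\ell-1)/2$ to the
age in \eqref{seq1}. It contributes $(\ell-1)/2$ to the age in \eqref{seq2}, and $\ell w\ge\alpha$ to
$\delta_E$. The spaces $V_S$ contribute equally to both ages. \QED

Let $u$ be the number of moved elliptic tails which are attached to fixed components.

\begin{Lem}
\label{lemtrace}
We have
\begin{equation}
\label{trace1}
10A\ge N-u .
\end{equation}
If $u=0$ and $S_0$ is a moved component which meets a fixed component, then
\begin{equation}
\label{trace2}
10A\ge N+N_{S_0}-2 .
\end{equation}
\end{Lem}

{\it Proof}. \quad For $0\le\theta<1$ we have $1-\cos2\pi\theta\le5\theta$. To see this, bound
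$1-\cos y$ by $y^2/2$ for $\theta\le1/4$, by $1+y-\pi/2$ for $1/4\le\theta\le2/5$, and by $2$
otherwise. Hence
$$
T:=r-\Rea\tr\bigl(\sigma|H^0(C,\omega_C^2)\bigr)\le5A .
$$
By \eqref{seq2}, $T$ is a sum of non-negative contributions from nodes and components. A node which
is not fixed by $\sigma$ contributes $1$, and we assign $1/2$ to each of its branches. These branches
lie on moved components. In this way $T=\sum T_S$, where $S$ runs over the moved components.

First suppose $\sigma(S)\ne S$. Then $V_S$ contributes its dimension $N_S+h-1$. This is at least
$N_S/2$, unless $h=0$ and $n=3$. In that case some node on $S$ is not fixed, since otherwise all
three nodes would join $S$ to $\sigma(S)$ and $C$ would have genus two. So $T_S\ge N_S/2$ in all
cases.

Next suppose $\sigma(S)=S$. Then $\sigma$ has at most $2h+2$ fixed points on $S^\nu$. Let $f$ of them
lie in $D_S$. We apply the holomorphic Lefschetz formula to $\omega^2_{S^\nu}(D_S)$, which has no
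higher cohomology. A fixed point with cotangent eigenvalue $z\ne1$ contributes $z/(1-z)$ if it lies
in $D_S$, and $z^2/(1-z)$ otherwise. The real parts are $-1/2$ and $-1/2-\Rea z\le1/2$. Hence
$\Rea\tr(\sigma|V_S)\le h+1-f$, and $V_S$ contributes at least $N_S-2+f$.

A branch in $D_S$ which is not fixed either belongs to a node which is not fixed, or belongs to a
self-node of $S$ whose two branches are exchanged. Let $n'$ be the number of branches in $D_S$ which
are not of this last kind. Then
\begin{equation}
\label{TS}
T_S\ge N_S-2+f+\frac{n'-f}{2}=N_S-2+\frac{n'+f}{2}.
\end{equation}
We have $n'\equiv N_S\pmod2$, and $n'=0$ only if $S=C$, in which case $N_S=2g-2$. So $N_S+n'\ge4$
unless $N_S=n'=1$, and then $S$ is an elliptic tail. Thus, if $S$ is not an elliptic tail,
$$
T_S\ge\frac{N_S+f}{2}.
$$

It remains to treat the moved elliptic tails with $\sigma(S)=S$. Each has $N_S=1$, and is attached at
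a fixed branch of an invariant component $S'$ which is not an elliptic tail. If $S'$ is moved, we
transfer to the tail the amount $1/2$ which this branch contributes to the term $f/2$ in $T_{S'}$.
After these transfers every moved component $S$ has at least $N_S/2$, except for the $u$ tails
attached to fixed components. So $T\ge(N-u)/2$, which gives \eqref{trace1}.

Now let $u=0$ and let $S_0$ meet a fixed component. Then $S_0$ is invariant and is not an elliptic
tail. It has $n'\ge1$, and at least one of its fixed branches is not used in a transfer. By
\eqref{TS} it retains at least $N_{S_0}-1$. Hence $T\ge N_{S_0}-1+(N-N_{S_0})/2$, which gives
\eqref{trace2}. \QED

\begin{Prop}
\label{proplocal}
Assume $g\ge7$. For every prime divisor $E$ of $X$ we have
\begin{equation}
\label{local}
A_E+\frac98\,\delta_E+5\,\delta_{1,E}\ \ge\ \varepsilon_E+\frac{N_E}{800}.
\end{equation}
\end{Prop}

{\it Proof}. \quad If $\sigma=1$, then $N=0$ and the weights are integers. Either $C$ is smooth and
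$\varepsilon_E=0$, or $\delta_E\ge1$. So we may assume $\sigma\ne1$ and $\varepsilon_E=1$.

Let $x$ be a node joining a fixed component to a moved component $S$. Then $S$ is invariant and its
branch at $x$ is fixed. If $m_S$ is the order of $\sigma$ on $S$, then \eqref{nodeaction} shows that
$m_Sw_x$ is a positive integer. We claim that $m_S\le2N_S+4$. For $h\ge2$ this follows from Wiman's
bound $m_S\le4h+2$, since $N_S\ge2h-1$. For $h=1$ we have $m_S\le6$, since $\sigma$ has a fixed point.
For $h=0$ there are only two fixed points, so $D_S$ contains a free orbit and $m_S\le n=N_S+2$.
Therefore
\begin{equation}
\label{weight}
w_x\ge\frac{1}{2N_S+4}.
\end{equation}

Suppose $u\ge1$. By \eqref{weight} we have $\delta_E\ge\delta_{1,E}\ge u/6$. Together with
\eqref{trace1} this shows that the left hand side of \eqref{local} is at least
$$
\frac{N-u}{10}+\frac{49}{48}\,u\ \ge\ 1+\frac{N}{48}.
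$$

Suppose $u=0$. If $A\ge1+N/800$ there is nothing to prove, so assume the contrary. Then
\eqref{trace1} gives $N\le10<2g-2$. Hence $C$ has a fixed component, and since $C$ is connected some
moved component $S_0$ meets a fixed component. By \eqref{trace2},
$$
N+N_{S_0}<12+\frac{N}{80},\qquad\hbox{so that}\qquad N+N_{S_0}\le12 .
$$
It follows that $N(2N_{S_0}+4)\le(12-N_{S_0})(2N_{S_0}+4)\le98$, and \eqref{weight} gives
$\delta_E\ge N/98$. Since $u=0$, we are not in the exceptional case of Theorem \ref{thmage}. By that
theorem and Lemma \ref{lemage} we have $A+\delta_E\ge1$. Therefore
$$
A+\frac98\,\delta_E\ge1+\frac{N}{784},
$$
which implies \eqref{local}. \QED

\section{General Type and Birational Automorphisms}

{\it Proof of Theorem \ref{main}}. \quad We have $g\ge401$ and $\eta=k/(g-1)\le1/400$. By
Proposition \ref{proplocal},
$$
A_E-\varepsilon_E-\frac{\eta}{2}N_E\ge-\frac98\,\delta_E-5\,\delta_{1,E}
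$$
for every $E$. We insert this in Proposition \ref{propcanonical} and use \eqref{mumford} and
\eqref{deltas}. Since $\delta$ and $\delta_1$ are effective on $X$ and $\lambda$ is nef, we get
\begin{equation}
\label{final1}
K_X\succeq(13-12\eta)\lambda-\Bigl(\frac{17}{8}-\eta\Bigr)\delta-5\delta_1
\succeq12.97\,\lambda-\frac{17}{8}(\delta+3\delta_1).
\end{equation}

Choose $j\in\{k,k+1\}$ such that $G=g+j$ is odd. By Proposition \ref{propU}, the general point of $Z$
lies in $U_j$. So \eqref{slope} holds on the cover $Y$ of section 4, and by push-forward it holds on
$X$. Now
$$
G+1\le(g-1)+4k\le1.01\,(g-1).
$$
Hence the coefficient of $\lambda$ in \eqref{slope} exceeds $5.94$. The three factors in the
coefficient of $\delta_1$ are at least $0.99$, $0.99$ and $4$, so this coefficient exceeds $3$. As
$\kappa=12\lambda-\delta$, we conclude that
\begin{equation}
\label{final2}
6.06\,\lambda\succeq\delta+3\delta_1 .
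\end{equation}
By \eqref{final1} and \eqref{final2},
$$
K_X\succeq\Bigl(12.97-\frac{17}{8}\cdot6.06\Bigr)\lambda=0.0925\,\lambda\succeq\tfrac1{11}\,\lambda .
$$
Since $\lambda$ is big on $X$, so is $K_X$. \QED

\begin{Cor}
\label{cororder}
For $g\ge24$ let $c(g)$ be the least codimension of an irreducible subvariety of $M_g$ which is not
of general type. Then
$$
\frac{g}{400}\le c(g)\le g-2 .
$$
In particular, every uniruled subvariety of $M_g$ has codimension at least $g/400$.
\end{Cor}

{\it Proof}. \quad The lower bound is Theorem \ref{main}, together with \cite{HM} and \cite{EH} for
$M_g$ itself. The upper bound is given by the hyperelliptic locus. \QED

\begin{Exmp}
For $2\le d\le(g+1)/2$ the locus of curves of gonality at most $d$ is irreducible of codimension
$g-2d+2$. It is therefore of general type when $0<g-2d+2<g/400$. Likewise, for $g\ge401$ every prime
divisor of $M_g$ is of general type.
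\end{Exmp}

We finish with the birational automorphisms. The idea of deducing their triviality from a statement
about divisors is due to Freitag, in the case of Siegel modular varieties (see \cite{Fr},
\cite{Ts}). We need the following result.

\begin{Thm}[\cite{BG}]
\label{thmBG}
The infimum of the numbers $s$ for which $s\lambda-\delta$ is $\bQ$-effective on $\Mst_g$ tends to
zero as $g\to\infty$.
\end{Thm}

Call a divisorial valuation of $\bC(M_g)$ {\it interior} if it is the order of vanishing along a
prime divisor of $M_g$. The order of a pluricanonical form at a divisorial valuation is measured on a
smooth model on which the valuation is a divisor.

\begin{Lem}
\label{leminterior}
Let $g$ be sufficiently large. A divisorial valuation $v$ of $\bC(M_g)$ is interior if and only if it
satisfies the following two conditions.
\begin{enumerate}
\item The residue field of $v$ is the function field of a variety of general type.
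\item For every $m\ge1$, every non-zero regular $m$-canonical form on a smooth projective model of
$M_g$ has order at most $13m$ at $v$.
\end{enumerate}
\end{Lem}

{\it Proof}. \quad Let $v$ be interior, with divisor $D$. Condition (1) is Theorem \ref{main}. By
\cite{AC2} we have $\Pic M_g^0=\bZ\lambda$, and the canonical class of $M_g^0$ is $13\lambda$. The
complement of $M_g^0$ in the Satake closure of $M_g$ has codimension two, and $\lambda$ is ample on
that closure. Intersecting with a general complete intersection curve, we see that every non-zero
effective divisor on $M_g^0$ has class $a\lambda$ with $a\ge1$. So the divisor of an $m$-canonical
form contains $D$ with multiplicity at most $13m$. This is (2).

Suppose that $v$ is not interior. Then it is either a boundary divisor of $\Mbar_g$ or exceptional
over $\Mbar_g$.

By \cite{HM}, the canonical class of $\Mbar_g$ is $13\lambda-2\delta-\delta_1$, and pluricanonical
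forms on its smooth locus are regular on a resolution. For large $g$ the class $13\lambda-30\delta$
is $\bQ$-effective by Theorem \ref{thmBG}. So for some $m$ there is an $m$-canonical form which, as a
section on the stack, vanishes to order at least $27m$ along every $\delta_i$. The map
$\Mst_g\to\Mbar_g$ is ramified of order two along $\delta_1$ and is unramified at the generic points
of the other boundary divisors. Thus this form has order at least $27m/2>13m$ along every boundary
divisor of $\Mbar_g$, and (2) fails for these divisors.

If $v$ is exceptional over $\Mbar_g$, extend it to the function field of a smooth projective finite
cover $M'\to\Mbar_g$, which exists by \cite{Lo}. The extension is a divisorial valuation which is
exceptional over $M'$. By Abhyankar's lemma \cite[VI.1.2]{Kol} its residue field is ruled. Hence the
residue field of $v$ is uniruled, and (1) fails. \QED

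\begin{Thm}
\label{thmbir}
For all sufficiently large $g$, the only birational automorphism of $M_g$ is the identity.
\end{Thm}

{\it Proof}. \quad The two conditions of Lemma \ref{leminterior} depend only on the function field.
So a birational automorphism $\phi$ permutes the interior valuations. Since $M_g$ is normal, $\phi$
restricts to an isomorphism $U\to U'$ between open subsets of $M_g^0$ whose complements in $M_g$ have
codimension at least two.

Let $\widetilde U$ and $\widetilde U'$ be their preimages in the Teichm\"uller space $T_g$. They are
complements of analytic subsets of codimension at least two in a contractible manifold, so they are
simply connected. The mapping class group acts freely on them, so they are the universal covers of
$U$ and $U'$. Hence $\phi$ lifts to a biholomorphism $\widetilde U\to\widetilde U'$. Since $T_g$ is
Stein, this lift and its inverse extend to $T_g$ by Hartogs' theorem. By Royden's theorem \cite{Ro}
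every biholomorphism of $T_g$ is induced by a mapping class. Therefore $\phi$ is the identity. \QED

\begin{Rmk}
We have not determined $c(g)$ exactly, and we do not know whether $c(g)/g$ has a limit. The constant
$1/400$ comes from the crude treatment of small moved subcurves in Proposition \ref{proplocal}.
\end{Rmk}

\end{document}
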